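\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem 1A}
\newtheorem*{theoremB}{Theorem 1B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Snowflaked Spheres Fit into Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

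\begin{abstract}
Let $(X,d)$ be a linearly locally connected metric $2$-sphere and $0<\alpha<1$. We show that the snowflake $(X,d^\alpha)$ is bi-Lipschitz equivalent to a surface in $\R^3$ if and only if its Assouad dimension is less than $3$. Hence $X$ embeds quasisymmetrically in $\R^3$ if and only if its conformal Assouad dimension is less than $3$. When $X$ is quasisymmetric to the round sphere, the surface can be chosen to bound a quasiball.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Snowflakes and quasisymmetric Maps}

Let $(X,d)$ be a metric space and $0<\alpha<1$. The space $(X,d^\alpha)$ is called a \emph{snowflake} of $X$. Its bi-Lipschitz embeddings in $\R^m$ are the maps $f\colon X\to\R^m$ with
\begin{equation}\label{eq:snow}
C^{-1}d(x,y)^\alpha\le |f(x)-f(y)|\le C\,d(x,y)^\alpha .
\end{equation}
The \emph{Assouad dimension} $\dim_A X$ is the infimum of all $s$ for which there is a constant $C$ such that each ball of radius $R$ is covered by $C(R/r)^s$ balls of radius $r\le R$. If it is finite, $X$ is \emph{doubling}. Assouad \cite{As} proved that a doubling space admits a map \eqref{eq:snow} for some $m$. Comparing dimensions gives $\dim_A X\le\alpha m$. The general constructions of \cite{As,NN} need a much larger $m$ than this inequality suggests.

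An embedding $f$ is \emph{quasisymmetric} if $d(x,y)\le t\,d(x,z)$ implies $d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$, for a fixed homeomorphism $\eta$ of $[0,\infty)$. The \emph{conformal Assouad dimension} of $X$ is the infimum of $\dim_A Y$ over all quasisymmetric images $Y$ of $X$. We refer to \cite{He} for these notions. A \emph{quasiball} is the image of the unit ball under a quasiconformal map of $\R^3$, and its boundary is a \emph{quasisphere}.

The space $X$ is \emph{linearly locally connected} (LLC) if there is $\lambda\ge1$ with two properties. Any two points in a ball $B(x,r)$ lie in a continuum in $B(x,\lambda r)$. Any two points outside $B(x,r)$ lie in a continuum outside $B(x,r/\lambda)$. This condition excludes cusps and thin necks. It is preserved by quasisymmetric maps.

\subsection{Curves and Surfaces}

For curves the embedding problem is well understood. Every doubling circle of bounded turning is quasisymmetric to the unit circle \cite{TV}. Herron and Meyer \cite{HM}, building on Rohde's snowflakes \cite{Ro}, showed that such a circle is bi-Lipschitz equivalent to a planar quasicircle as soon as its Assouad dimension is less than $2$.

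For surfaces the work has mostly concerned special classes. Bishop \cite{Bi} found a quasisphere without rectifiable curves. David and Toro \cite{DT} obtained maps \eqref{eq:snow} in codimension one when $\alpha$ is very close to $1$ and $X$ is very close to Euclidean at all scales (Reifenberg flat). Theirs is the earlier result closest to ours; see also the survey \cite{DPT}. Meyer \cite{Me} proved that snowballs, which are built in $\R^3$ from symmetric patterns of cubes, are quasiballs.

On the other hand, many fractal spheres are given abstractly, with no ambient space. Examples are the Ahlfors $2$-regular LLC spheres, which Bonk and Kleiner \cite{BK} showed to be quasisymmetric to the round sphere, and the visual spheres of expanding Thurston maps \cite{BM}, which often are not. We ask which metric spheres occur as surfaces in $\R^3$, and which occur as quasispheres.

\subsection{Results and Outline}

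For snowflakes of LLC spheres, dimension is the only obstruction.

\begin{theorem}\label{thm:1}
Let $X$ be an LLC metric space homeomorphic to the $2$-sphere, $0<\alpha<1$, and $m\ge3$. There is a map $f\colon X\to\R^m$ satisfying \eqref{eq:snow} if and only if
\[\dim_A X<\alpha m .\]
\end{theorem}

The case of main interest is $m=3$. The theorem settles the quasisymmetric embedding problem for LLC spheres.

\begin{corollary}\label{cor:2}
An LLC metric $2$-sphere embeds quasisymmetrically in $\R^m$, $m\ge3$, if and only if its conformal Assouad dimension is less than $m$.
\end{corollary}

If $X$ is quasisymmetric to the unit sphere $\SB\subset\R^3$, the embedding can be chosen to extend to all of space.

\begin{theorem}\label{thm:3}
Let $d$ be a metric on $\SB$ such that $\id\colon\SB\to(\SB,d)$ is quasisymmetric, and let $0<\alpha<1$. There is a quasiconformal map $f\colon\R^3\to\R^3$ satisfying \eqref{eq:snow} on $\SB$ if and only if $\dim_A(\SB,d)<3\alpha$.
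\end{theorem}

\begin{remarks}
(1) By \cite{BK} and Theorem \ref{thm:3}, every snowflake with $2/3<\alpha<1$ of an Ahlfors $2$-regular LLC sphere is bi-Lipschitz equivalent to a quasisphere. The exponent $\alpha=1$ has to be excluded, since Laakso's construction \cite{La} gives such a sphere with no bi-Lipschitz embedding in any $\R^m$.

(2) Let $g$ be an expanding Thurston map without periodic critical points. Take a visual metric whose expansion factor $\Lambda$ is less than the combinatorial expansion factor of $g$. It is LLC, Ahlfors regular of dimension $\log\deg g/\log\Lambda$, and bi-Lipschitz equivalent to a snowflake of another visual metric \cite[Chapters 8, 16, 18]{BM}. So it is bi-Lipschitz equivalent to a surface in $\R^3$ exactly when $\deg g<\Lambda^3$, whether or not $g$ is conjugate to a rational map.
\end{remarks}

The proof of Theorem \ref{thm:1} has two halves. They are linked by the notion of a \emph{tower}, which is a sequence of smooth manifolds of bounded geometry joined by contracting diffeomorphisms. Definitions are given in Section \ref{sec:towers}.

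\begin{theoremA}
Let $X$ be a doubling LLC $2$-sphere and $s>\dim_A X$. There is a constant $C$ such that, for all small $\tau>0$, $X$ is approximated with ratio $\tau$ by $2$-dimensional towers with contraction $C\tau$ and growth $\tau^{-s}$.
\end{theoremA}

This is proved in Section \ref{sec:approx}. Triangulations of $X$ at every scale were constructed in \cite{BK}. The additional requirement here is that consecutive triangulations be related by homeomorphisms with essentially the least possible Lipschitz constant. We obtain these from Tutte's theorem on planar graphs.

\begin{theoremB}
Let the compact metric space $X$ be approximated with ratio $\tau$ by $n$-dimensional towers with contraction $\mu$ and growth $\omega$. If $m>n$, $\mu<\tau^\alpha$, and $\omega<\tau^{-\alpha m}$, then there is a map $f\colon X\to\R^m$ satisfying \eqref{eq:snow}.
\end{theoremB}

As in the theorem of Nash and Kuiper \cite{Na,Ku}, we start with embeddings that are too short and stretch them by oscillations. However we do not try to control the induced metric. We thicken the manifolds to dimension $m$ and keep track of an upper bound for the derivative and a lower bound for the Jacobian. If the Jacobian is much too small, some direction is compressed very strongly. Stretching in that direction raises the Jacobian at little cost to the derivative (Section \ref{sec:jac}).

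Done at all scales, this removes only a small part of the exponential rate at which the Jacobian is lost. The point of Section \ref{sec:inflate} is that this part does not depend on any multiplicative constant accumulated so far. Thus finitely many repetitions remove the whole loss.

The three main statements are deduced in Section \ref{sec:main}.

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. The open $r$-neighborhood of $V$ is $U_r(V)$, its volume is $|U_r(V)|$, and $tB$ is the ball $B$ dilated by $t$ about its center. For a smooth map $F$ between Riemannian manifolds, $J_F=|\det DF|$, and $D^2F$ is the covariant derivative of $DF$. Norms are operator norms, so
\begin{equation}\label{eq:chain}
|D^2(F\circ H)|\le |D^2F|\,|DH|^2+|DF|\,|D^2H| .
\end{equation}
If each member of a family is near fewer than $N$ others, the family can be divided into $N$ \emph{colors} so that no two members of the same color are near each other. We use this repeatedly.

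\section{Towers}\label{sec:towers}

\begin{definition}
Let $0<\mu\le1/2$ and $\omega,L\ge1$. A \emph{tower} with \emph{contraction} $\mu$ and \emph{growth} $\omega$ is a finite or infinite sequence $S_0,S_1,\dots$ of Riemannian manifolds diffeomorphic to the standard $n$-sphere, together with diffeomorphisms $h_j\colon S_{j+1}\to S_j$. Writing $h_{j,k}=h_j\circ\dots\circ h_{k-1}$, we require:
\begin{itemize}
\item[(T1)] Each point of $S_j$ is the center $\zeta(0)$ of a chart $\zeta\colon B^n(0,2)\to S_j$ with $|D\zeta|,|D\zeta^{-1}|,|D^2\zeta|\le L$.
\item[(T2)] $|Dh_j|\le\mu$ and $|Dh_j^{-1}|,|D^2h_j|\le L$.
\item[(T3)] $|h_{j,k}^{-1}(B(x,1))|\le L\omega^{k-j}$ for all $x\in S_j$ and $k\ge j$.
\end{itemize}
\end{definition}

\begin{definition}
The space $X$ is \emph{approximated with ratio} $\tau\in(0,1)$ by such towers if there are $r_0>0$ and arbitrarily long towers, all with the same $L$ and $S_0$, and bijections $\phi_j\colon X\to S_j$ with the following properties. Put $r_j=r_0\tau^j$. For all $p,q\in X$,
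\begin{itemize}
\item[(A1)] $\dist(\phi_jp,\phi_jq)\le1$ implies $d(p,q)\le Lr_j$;
\item[(A2)] $d(p,q)\le r_j$ implies $\dist(\phi_jp,\phi_jq)\le L$;
\item[(A3)] $\dist(h_j\phi_{j+1}p,\phi_jp)\le L$.
\end{itemize}
\end{definition}

So length $1$ in $S_j$ corresponds to distance $r_j$ in $X$. Since $\mu\le1/2$, condition (A3) gives
\begin{equation}\label{eq:A3}
\dist(h_{j,k}\phi_kp,\phi_jp)\le2L\qquad(j\le k).
\end{equation}

The simplest example consists of the round $n$-spheres of radius $2^j$, where $\tau=\mu=1/2$ and $\omega=2^n$. For it Theorem 1B, followed by a blow-up, gives the maps $\R^n\to\R^m$ with exponents $n/m<\alpha<1$ asked for in \cite[Section 8]{Me}. In this example the $h_j$ are similarities. In general the dilatation of $h_{j,k}$ grows exponentially, and its Jacobian is far from constant.

\section{Approximating the Sphere}\label{sec:approx}

In this section $X$ is a doubling LLC $2$-sphere. For a triangulation $\TC$ of $X$ let $|\TC|$ be the corresponding surface built from equilateral triangles of side $1$, with its path metric. It comes with a homeomorphism to $X$. We call $\TC$ an \emph{$(r,K)$-triangulation} if its triangles have $d$-diameter at most $Kr$, and each ball of radius $r$ in $X$ meets at most $K$ of them.

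A family of piecewise linear (PL) homeomorphisms $|\TC'|\to|\TC|$ has \emph{finite type} if only finitely many maps occur as their restrictions to vertex stars, up to simplicial isomorphisms of domain and range.

\subsection{Short Maps of Disks}

\begin{lemma}\label{lem:tutte}
Let $D$ be a triangulated disk in which no interior edge has both ends on $\partial D$. Let $k(x,y)$ be the least number of edges in a path from $x$ to $y$. Let $h$ be a homeomorphism of $\partial D$ onto the boundary of a convex polygon $P$ that is affine on edges and satisfies $|h(x)-h(y)|\le l\,k(x,y)$ for all boundary vertices. Then $h$ extends to a homeomorphism $D\to P$ that is affine on triangles and maps each edge to a segment of length at most $2l$.
\end{lemma}

\begin{proof}
Extending each coordinate as a Lipschitz function, we can place the interior vertices so that all edges have length at most $\sqrt2\,l$. Now place them so as to minimize
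\[\sum_{\text{edges }xy}\exp\bigl(t\,|h(x)-h(y)|^2\bigr).\]
For large $t$, comparison with the first placement shows that all edges have length at most $2l$. At the minimum every interior vertex is a convex combination of its neighbors with positive weights. Tutte's theorem \cite{Tut}, in the form given by Floater \cite[Theorem 4.1]{Fl}, says that such a map with convex boundary values is injective unless an interior edge with both ends on $\partial D$ is mapped into $\partial P$. There is no such edge.
\end{proof}

\subsection{Coarsening a Triangulation}

\begin{prop}\label{prop:coarse}
There are $K,r_0,\epsilon_0>0$, depending only on $X$, with the following property. Let $r\le r_0$, $\epsilon\le\epsilon_0$, and let $\TC'$ be a triangulation of $X$ whose triangles have diameter at most $\epsilon r$. Then there is an $(r,K)$-triangulation $\TC$ such that the identity of $X$ is a $K\epsilon$-Lipschitz PL map $h\colon|\TC'|\to|\TC|$.

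If $\epsilon$ is fixed, as well as a bound for the number of triangles of $\TC'$ meeting a ball of radius $r$, then the resulting maps $h$ have finite type.
\end{prop}

\begin{proof}
Rescale so that $r=1$. Then $\diam X$ is as large as we wish. ``Bounded'' means bounded in terms of the doubling and LLC constants. Paths are edge paths of $\TC'$. Give each edge the length $\epsilon$, and let $\ell$ be the resulting distance between vertices. Then $d\le\ell$.

We first build a graph $\Gamma$ in $\TC'$, from paths called \emph{bodies} and \emph{connectors}. Both are referred to as \emph{pieces}. They are added color by color, in the spirit of the construction of quasi-arcs in \cite{Tuk,Ma}.

\smallskip
\emph{Step 1: Bodies.} Take a maximal set of vertices that is $1$-separated with respect to $d$. Join any two of them at distance at most $3$ by a simple path of bounded diameter, which exists since $X$ is LLC. Divide these paths into boundedly many colors so that paths of equal color are more than $10$ apart. We treat one color after another.

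To treat a path $\gamma$, start with an empty list $\SC$ of bodies. Repeat the following until the last vertex of $\gamma$ has $\ell$-distance less than $1$ from $\bigcup\SC$. Let $v$ be the first vertex of $\gamma$ such that $v$ and all later vertices have $\ell$-distance at least $1$ from $\bigcup\SC$. Let $w$ be the first vertex from $v$ on that has $\ell$-distance less than $1$ from some existing body $B$. The part of $\gamma$ from $v$ up to, but excluding, $w$ becomes a new body, unless it is empty. Add it and $B$ to $\SC$. If there is no $w$, the rest of $\gamma$ becomes the new body.

The body $B$ was not yet in $\SC$, so it existed before $\gamma$ was treated. Thus the number of new bodies exceeds the number of old bodies near $\gamma$ by at most one. By induction on the color, boundedly many bodies meet any unit ball. Bodies have bounded diameter and mutual $\ell$-distance at least $1$. Call two bodies \emph{adjacent} if their $\ell$-distance is at most $3$. The final list $\SC$ is connected under adjacency, all its members come within $1$ of $\gamma$, and both ends of $\gamma$ have $\ell$-distance less than $1$ from $\bigcup\SC$.

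\smallskip
\emph{Step 2: Connectors.} For each pair of adjacent bodies choose vertices $p,p'$ on them with $\ell(p,p')\le3$. Use boundedly many colors so that the points $p$ of equal color are more than $200$ apart. Again we treat one color after another.

To treat a pair, let $Z$ be the union of all existing pieces that meet $B(p,50)$. As long as $p$ and $p'$ lie in different components of $Z$, choose vertices $x,y$ in different components of $Z$ minimizing
\[\ell(x,y)+\tfrac1{10}\max\{d(p,x),d(p,y)\}.\]
The minimum is at most $3.3$, so $x$ and $y$ are within $33$ of $p$. Make an $\ell$-geodesic $\beta$ from $x$ to $y$ a connector, and add it to $Z$. For every vertex $z\in\beta$ and every vertex $w$ of an earlier piece,
\begin{equation}\label{eq:transv}
\ell(z,\{x,y\})\le2\,\ell(z,w).
\end{equation}
Indeed, let $t$ be the left side and suppose $\ell(z,w)<t/2$. Then $w\in Z$, and one of the pairs $(x,w)$, $(w,y)$ is a competitor. For it the first term drops by more than $t/2$, while the second grows by at most $3t/20$. This contradicts minimality. In particular $\beta$ meets earlier pieces only in its ends.

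Pairs of equal color are treated simultaneously, one connector per round. Each connector lowers the number of components of $Z$. By induction on the color, the total number $N$ of rounds is bounded, and so is the number of pieces meeting a unit ball. The \emph{rank} of a connector is the number of its round, and bodies have rank $0$. Connectors of equal rank are more than $100$ apart.

Let $c=3^{-2N-1}$. At every moment of the construction the following holds.
\begin{itemize}
\item[($*$)] Two vertices $x,y$ on pieces, with $\ell(x,y)<c$, are joined by a path consisting of part of one body and of parts of connectors of total length at most $\ell(x,y)/c$. All these pieces come within $1$ of $x$ or $y$.
\end{itemize}
To see this, move the point on the piece of higher rank to the nearer end of that piece. By \eqref{eq:transv} the distance of the two points at most triples. After at most $2N$ moves they lie on pieces of equal rank. Their distance is still less than $1$, so they lie on the same piece, and ($*$) follows.

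By ($*$) every connector has length at least $c$, since its ends were in different components of $Z$. Let $\Gamma$ be the union of all pieces.

\smallskip
\emph{Step 3: Collapsing.} The ends of later connectors cut each connector into boundedly many subpaths. Divide the longest into three paths of comparable length, called \emph{gates}. This is possible if $\epsilon_0$ is small, and gates have length $\gtrsim1$. Remove the interiors of all gates from $\Gamma$ and call the remaining components \emph{clusters}. By induction on the rank, clusters are trees of bounded diameter.

Collapsing each cluster to a point turns $X$ into a sphere $\bar X$, and $\Gamma$ into a graph $\GC\subset\bar X$ whose edges are the gates. It has no loops or double edges. Give its edges length $1$, and let $g\colon\Gamma\to\GC$ be the collapsing map, affine on gates. By ($*$),
\begin{equation}\label{eq:glip}
\dist_\GC(g(x),g(y))\lesssim\ell(x,y)\qquad\text{for vertices }x,y\in\Gamma\text{ with }\ell(x,y)<c .
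\end{equation}

\smallskip
\emph{Step 4: Faces.} We claim that each point of $\bar X$ lies in a Jordan domain that is bounded by a cycle of $\GC$ and whose preimage in $X$ has bounded diameter.

By Steps 1 and 2 we can assign to each vertex $v$ of $\TC'$ a vertex $\hat v\in\Gamma$ with $d(v,\hat v)\le2$, such that for each edge $vw$ the points $\hat v,\hat w$ are joined in $\Gamma$ by a path of bounded diameter. Fix $x\in X$, a large constant $R$, and a point $x'$ with $d(x,x')>2\lambda R$. Let $\gamma$ be the boundary mod $2$ of the sum of all triangles meeting $B(x,R)$. It is nonzero in $H_1(X\setminus\{x,x'\};\Z/2)$. Replace each edge $vw$ of $\gamma$ by the path from $\hat v$ to $\hat w$. The result $\hat\gamma$ differs from $\gamma$ by a sum of loops of bounded diameter that meet $\gamma$. If $R$ is large, none of these loops separates $x$ from $x'$, because $X$ is LLC. So $\hat\gamma$ is nonzero as well.

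Now $\hat\gamma$ is a sum of Jordan curves in $\Gamma$ that project to simple cycles of $\GC$ and use only gates of $\hat\gamma$. One of them separates $x$ from $x'$. It lies in $B(x,2R)\setminus B(x,R/2)$, together with the clusters it meets. Since $X$ is LLC, all points outside $B(x,2\lambda R)$ are on the side of $x'$. The claim follows.

Take a minimal cover of $\bar X$ by such domains, and let $\GC'$ be the union of their boundaries. Two domains of the cover that intersect are not nested, and their closures do not cover $\bar X$. Hence their boundaries have at least two common points. Thus $\GC'$ is $2$-connected, and each of its faces is bounded by a simple cycle. Each face lies in a domain of the cover. So it has bounded diameter and a bounded number of sides.

\smallskip
\emph{Step 5: The homeomorphism.} Let $\TC$ be the complex obtained by coning off every face of $\GC'$. Identify each face of $|\TC|$ simplicially with a regular polygon of side $1$. This distorts lengths by a bounded factor. For a small $\delta\le\epsilon$ cut off from each polygon the corner triangles with legs $\delta$. The corners at a vertex $v$ of $\GC'$ form a disk $P_v$. What remains of a face $f$ is a convex polygon $P_f$.

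Let $D_v\subset|\TC'|$ be the simplicial neighborhood of the cluster $v$ in the second barycentric subdivision. These are disjoint disks. Together with the gates of $\GC'$ they divide the rest of $|\TC'|$ into disks $D_f$, in the same pattern as the $P_v$ and $P_f$. Map the part of each gate outside the disks $D_v$ affinely to the corresponding long side of $P_f$. Map each arc $D_v\cap D_f$ to the corresponding short side, with equally spaced vertices. This defines $h$ on all $\partial D_v$ and $\partial D_f$.

Extend $h$ to a PL homeomorphism $D_v\to P_v$, depending on $\delta$ only by scaling. It is $\epsilon$-Lipschitz if $\delta$ is small.

Triangulate $D_f$ by the third barycentric subdivision, so that no interior edge has both ends on $\partial D_f$. Each vertex $x\in\partial D_f$ lies in a triangle of $\TC'$ having a vertex $x^*\in\Gamma$ with $g(x^*)\in\partial f$ and $|h(x)-g(x^*)|\lesssim\epsilon$. For distinct $x,y$ we have $\ell(x^*,y^*)\lesssim\epsilon\,k(x,y)$. A shortest path in $\GC$ of length less than $1$ between points of $\partial f$ stays in $\partial f$. So \eqref{eq:glip} gives
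\[|h(x)-h(y)|\lesssim\epsilon\,k(x,y)\]
if the right side is small. Otherwise this holds since $P_f$ is bounded. Lemma \ref{lem:tutte} now extends $h$ over $D_f$. The triangles of the subdivision have finitely many shapes, so the Lipschitz constant is $\lesssim\epsilon$.

We regard $\TC$ as a triangulation of $X$ by means of $h$. Its triangles have bounded diameter by Step 4. Each has a gate as its base, so boundedly many meet a unit ball. Finally, under the last assumption of the proposition, the disks $D_v$ and $D_f$ with their boundary patterns have finitely many combinatorial types. We then use a single $\delta$, and a single extension for each type.
\end{proof}

\subsection{Smoothing}

Near a vertex of valence $k$ the metric of $|\TC|$ is $ds^2+(k/6)^2s^2d\vartheta^2$, where $\vartheta\in\R/2\pi\Z$. Use $(s,\vartheta)$ as polar coordinates of a smooth chart. Replace $k/6$ by a smooth positive function of $s$, depending only on $k$, that equals $1$ for $s\le1/8$ and $k/6$ for $s\ge1/4$. We obtain a Riemannian sphere $S(\TC)$. If valences are at most $K$, it satisfies (T1) and is bi-Lipschitz to $|\TC|$, with constants depending only on $K$.

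The next lemma is of a standard kind; compare \cite{MP}.

\begin{lemma}\label{lem:smooth}
Consider a family of finite type of $l$-Lipschitz PL homeomorphisms $h\colon|\TC'|\to|\TC|$, where all valences are at most $K$. Each $h$ is within distance $1$ of a diffeomorphism $\tilde h\colon S(\TC')\to S(\TC)$ with $|D\tilde h|\le C(K)\,l$, such that $|D\tilde h^{-1}|$ and $|D^2\tilde h|$ are bounded over the family.
\end{lemma}

\begin{proof}
Subdivide, using finitely many patterns, so that $h$ maps each triangle affinely into a triangle of $\TC$. Unfold the two triangles at an edge $[0,a]\times\{0\}$, and also their images. There $h(x,y)=P(x,y)+|y|v$, with $P$ affine. Fix a smooth function $\beta$ with $|\beta'|\le1$ and $\beta(t)=|t|$ for $|t|\ge1/2$. Fix a smooth $w>0$ on $(0,a)$ that equals $x$ near $0$ and $a-x$ near $a$. On the lens $|y|\le\eta w(x)$ replace $|y|$ by $\eta w\,\beta(y/(\eta w))$. The new derivative is within $O(\eta)$ of the segment between the two values of $Dh$. These differ by a matrix of rank at most one, so the determinant does not vanish on the segment. For small $\eta$ the new map is therefore a local diffeomorphism away from the vertices. It agrees with $h$ on the boundary of each lens, so it is a homeomorphism.

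Near a vertex the map now has the form $(s,\vartheta)\mapsto(s\,u(\vartheta),b(\vartheta))$, where $u>0$ and $b'>0$ are smooth and $u,|u'|,ub'\le C(K)\,l$. Take small $s_0$ and $\eta'<\min u$, and let $\chi$ increase smoothly from $0$ to $1$ on $[s_0/2,s_0]$. Replace $u$ by $\eta'+\chi(s)(u-\eta')$, and $b$ by $\vartheta+\chi(2s)(b-\vartheta)$. The result is a diffeomorphism that is linear near the vertex. Its derivative is at most $C(K)\,l$ if $\eta'$ is small. Only finitely many local models occur, which gives the remaining bounds.
\end{proof}

\subsection{Proof of Theorem 1A}\label{sec:pf1A}

Let $K\tau\le\epsilon_0$, $r_j=r_0\tau^j$, and $J\in\N$. Proposition \ref{prop:coarse}, applied to any sufficiently fine triangulation, gives an $(r_J,K)$-triangulation $\TC_J$. Applying it repeatedly with $\epsilon=K\tau$, we get $(r_j,K)$-triangulations $\TC_j$ for $j=J-1,\dots,0$. The maps $|\TC_{j+1}|\to|\TC_j|$ are $K^2\tau$-Lipschitz. As $j$ and $J$ vary they have finite type.

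Let $S_j=S(\TC_j)$, let $\phi_j\colon X\to S_j$ be the identification, and let $h_j$ be given by Lemma \ref{lem:smooth}. Then (T1) and (T2) hold with $\mu=C\tau$, where $C$ is independent of $\tau$. Conditions (A1) and (A3) are clear. Two points at distance at most $r_j$ lie in a continuum of diameter $\lesssim r_j$, which meets boundedly many triangles of $\TC_j$. This is (A2). By \eqref{eq:A3} and (A1), the set $h_{j,k}^{-1}(B(x,1))$ corresponds to a subset of $X$ of diameter $\lesssim r_j$. It meets $\lesssim\tau^{-s(k-j)}$ triangles of $\TC_k$. This is (T3).

There are finitely many possibilities for the complex $\TC_0$, so one of them occurs for arbitrarily large $J$. \qed

\section{Raising the Jacobian}\label{sec:jac}

In this section $B$ is the open unit ball of $\R^m$, $m\ge2$.

\begin{prop}\label{prop:jac}
For $0<\kappa\le1$ and $a\in\N$ there is an integer $A=A(m,\kappa,a)\ge a$ such that the following holds for all $\Lambda\ge\Lambda_0(m,\kappa,a)$. Let $F$ be a smooth map from $2B$ to a Riemannian $m$-manifold with $|DF|\le1$ and $|D^2F|\le\Lambda^a$. Let $V\subset B$ satisfy
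\begin{equation}\label{eq:thin}
|U_t(V)|\le\Lambda t^\kappa\qquad\text{for }\Lambda^{-A}\le t\le1 .
\end{equation}
Then there is a compactly supported diffeomorphism $\Phi$ of $2B$ such that
\begin{enumerate}
\item $|\Phi-\id|\le\Lambda^{-a}$, \ $|D\Phi|,|D^2\Phi|\le\Lambda^A$, and $J_\Phi\ge c(m)>0$;
\item $|D(F\circ\Phi)|\le4$;
\item for each $x\in U_{\Lambda^{-A}}(V)$ we have $J_\Phi(x)\ge\Lambda$ or $J_F(\Phi(x))\ge\Lambda^{-A}$.
\end{enumerate}
\end{prop}

We will stretch $V$ along lines that $F$ compresses, as in Knothe's rearrangement \cite{Kn}. This requires $V$ to be sparse on every line, which is arranged beforehand by a random bi-Lipschitz map.

\subsection{Scales}

Constants may depend on $m,\kappa,a$, and $\Lambda$ is large compared to them. With $N=N(m)$ as below, put
\[\eta=\Lambda^{-3},\qquad b=\lceil\eta^{-2/\kappa}\rceil,\qquad\sigma=b^{-5N},\qquad r=b^{-5N-a-1}.\]
Let $\{x_i\}$ be a maximal $r/2$-separated subset of $\frac32B$, and $B_i=B(x_i,r)$. We choose $N$ so that these balls can be given colors $c=1,\dots,N$ with the balls $2B_i$ of each color disjoint. Each color gets its own range $p_c\le k<q_c$ of scales $b^{-k}$, where
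\[p_1=5N+a+4,\qquad q_c=\lceil2(mp_c+1)/\kappa\rceil,\qquad p_{c+1}=q_c+3 .\]
These integers do not depend on $\Lambda$. We take $A$ so large that $\Lambda^A$ exceeds the finitely many powers of $b$ that occur below. From now on $k$ lies in one of the $N$ ranges. A \emph{$k$-cube} is a closed cube of the grid $b^{-k}\Z^m$.

\begin{lemma}\label{lem:sparse}
There are unions $E_k$ of $(k+1)$-cubes meeting $V$ such that $|E_k\cap Q|\le\eta|Q|$ for every $k$-cube $Q$, and $V\subset\bigcup_{p_c\le k<q_c}E_k$ for every color $c$.
\end{lemma}

\begin{proof}
Fix $c$ and write $p=p_c$, $q=q_c$. Let $V'$ be the union of the $q$-cubes meeting $V$, and $\delta(Q)=|Q\cap V'|/|Q|$. Let $E_k$ consist of the $(k+1)$-cubes $Q'$ whose parent $Q$ satisfies $0<\delta(Q)\le\eta\,\delta(Q')$. The first claim is Chebyshev's inequality. By \eqref{eq:thin} every $p$-cube has
\[\delta(Q)\le b^{1+mp-\kappa q}\le b^{-\kappa q/2}\le\eta^{q}.\]
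A $q$-cube in $V'$ has $\delta=1$. So in its chain of ancestors $\delta$ grows at least once by the factor $1/\eta$. This is the second claim.
\end{proof}

Let $E_k^t$ be the $tb^{-k-1}$-neighborhood of $E_k$. Then $E_k^4\subset\frac54B$, and $E_k^4$ has density $\lesssim\eta$ in every ball of radius $b^{-k}$. Put $\ell_k=b^{2-k}$.

\subsection{Bending the Lines}

\begin{lemma}\label{lem:bend}
There is a compactly supported diffeomorphism $G$ of $2B$ with $|G-\id|\le b^{-p_1}$, $|DG-\id|\le1/2$, and $|D^2G|\lesssim b^{q_N}$, such that for every $k$ and every segment $I\subset\R^m$ of length $\ell_k$,
\begin{equation}\label{eq:lines}
\operatorname{length}\bigl(I\cap G^{-1}(E_k^3)\bigr)\lesssim\eta\,\ell_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth, supported in $(-1,1)^m$, and equal to $1$ on $[-\frac12,\frac12]^m$. Put
\[G(x)=x+\theta\sum_kb^{-k}\sum_{z\in\Z^m,\ |z|<\frac32b^k}\varphi(b^kx-z)\,Z_{k,z},\]
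where the $Z_{k,z}$ are independent and uniformly distributed in $B$. For a small constant $\theta>0$ the three bounds on $G$ always hold.

Fix $k$ and $I$, and condition on all $Z_{k',z}$ with $k'\ne k$. For each $x$ the probability that $G(x)\in E_k^4$ is $\lesssim\eta$. Indeed, we may assume $|x|<4/3$. Then $\varphi(b^kx-z)=1$ for some $z$. Given all variables except this $Z_{k,z}$, the point $G(x)$ is uniformly distributed in a ball of radius $\theta b^{-k}$.

Cut $I$ into $b^2$ equal parts, and let $Y_i\in[0,1]$ be the proportion of the $i$-th part that $G$ maps into $E_k^4$. Its mean is $\lesssim\eta$. The $Y_i$ with $i$ in a fixed residue class modulo $2m+2$ are independent. By Hoeffding's inequality \cite{Ho}, the average of $n$ independent variables with values in $[0,1]$ exceeds its mean by $\eta$ with probability at most $e^{-2n\eta^2}$. Since $b^2\eta^2\ge b$, we get \eqref{eq:lines} for $I$, with $E_k^4$ in place of $E_k^3$, except with probability $\lesssim e^{-b/C}$.

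There are at most $b^{C}$ segments such that every segment of length $\ell_k$ meeting $2B$ is pointwise within $b^{-k-2}$ of one of them. For large $b$, some $G$ works for all of these and all $k$. As $G$ is $2$-Lipschitz, it satisfies \eqref{eq:lines} for every segment.
\end{proof}

\subsection{Proof of Proposition \ref{prop:jac}}

Choose smooth functions $0\le w_k\le1$ that equal $1$ on $G^{-1}(E_k^2)$, vanish outside $G^{-1}(E_k^3)$, and satisfy $|D^jw_k|\lesssim b^{j(k+1)}$ for $j=1,2$. For a unit vector $\xi$ let
\[u_{k,\xi}(x)=\int_0^\infty w_k(x-t\xi)\,e^{-t/\ell_k}\,dt .\]
From \eqref{eq:lines} and an integration by parts,
\begin{equation}\label{eq:u}
0\le u_{k,\xi}\lesssim\eta\,\ell_k,\qquad\partial_\xi u_{k,\xi}=w_k-u_{k,\xi}/\ell_k,\qquad|Du_{k,\xi}|\lesssim b^3 .
\end{equation}

Call $B_i$ \emph{active} if $|DF(x_i)\xi_i|\le\sigma$ for some unit vector $\xi_i$. Let $0\le\chi_i\le1$ be a standard cutoff function, equal to $1$ on $B_i$ and supported in $2B_i$. For an active ball of color $c$ put
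\[\psi_i=\Lambda^2\chi_i\sum_{p_c\le k<q_c}u_{k,\xi_i}.\]
Since $\Lambda^2\eta=1/\Lambda$, $\ell_k\le r$, and $b\ge\Lambda^6$, we obtain from \eqref{eq:u}
\begin{equation}\label{eq:psi}
|\psi_i|\le b^{2-p_c}/N,\qquad|D\psi_i|\le b^4,\qquad1+\partial_{\xi_i}\psi_i\ge\tfrac12+\Lambda^2\chi_i\sum_{p_c\le k<q_c}w_k .
\end{equation}
Let $\Psi_c=\id+\sum\psi_i\xi_i$, summed over the active balls of color $c$. In $2B_i$ this map is increasing on each line parallel to $\xi_i$, and its Jacobian is $1+\partial_{\xi_i}\psi_i$. So it is a diffeomorphism. Define
\[\Phi=\Psi_1\circ\dots\circ\Psi_N\circ G^{-1}.\]
Given $x$, let $y_N=G^{-1}(x)$ and $y_{c-1}=\Psi_c(y_c)$, so that $y_0=\Phi(x)$. Then $|y_c-x|\le r/2$ for all $c$, and
\begin{equation}\label{eq:move}
|y_c-y_N|\le b^{-q_c-1}\qquad(1\le c\le N).
\end{equation}
Statement (1) follows, with $c(m)=2^{-N-m}$.

For (2) write $D\Psi_c(y_c)=\id+R_c$. Then
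\[(\id+R_1)\cdots(\id+R_N)=\id+\sum_cR_c(\id+R_{c+1})\cdots(\id+R_N).\]
The $c$-th summand has norm at most $(2b^4)^N$. If it is not zero, its range is spanned by $\xi_i$ for an active ball with $y_c\in2B_i$. Then $|y_0-x_i|\le3r$. As $3r\Lambda^a\le\sigma/2$, we have $|DF(y_0)\xi_i|\le2\sigma$. Hence
\[|D(F\circ\Phi)(x)|\le\bigl(1+2\sigma N(2b^4)^N\bigr)\,|DG^{-1}(x)|\le4 .\]

For (3) choose $i$ with $x\in\frac12B_i$, and let $c$ be its color. If $B_i$ is not active, all singular values of $DF(y_0)$ are at least $\sigma/2$, and $J_F(y_0)\ge\Lambda^{-A}$. Suppose $B_i$ is active. By Lemma \ref{lem:sparse}, $x\in E_k^1$ for some $p_c\le k<q_c$. By \eqref{eq:move}, $G(y_c)\in E_k^2$. So $w_k(y_c)=\chi_i(y_c)=1$, and \eqref{eq:psi} gives $J_\Phi(x)\ge2^{-N-m}\Lambda^2\ge\Lambda$. \qed

\section{Inflating a Tower}\label{sec:inflate}

\subsection{Corrections}

Fix a tower, an integer $m>n$, and a number $\rho$ with
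\[\mu<\rho,\qquad\omega\rho^m<1 .\]
We call $m,n,L,\mu,\omega,\rho$ the \emph{data}. Indices always stay within the length of the tower, and no constant depends on this length.

Let $M_j=S_j\times\R^{m-n}$. In each $M_j$ we write $W(t)=\{(x,z):|z|\le t\}$ and $W=W(1)$. Define
\[I_{j,k}\colon M_k\to M_j,\qquad I_{j,k}(x,z)=\bigl(h_{j,k}(x),\mu^{k-j}z\bigr).\]
A \emph{$\delta$-correction} is a diffeomorphism of some $M_j$ that is the identity outside $W(1/2)$ and moves no point by more than $\delta$. Given $j$, a period $T\in\N$, and $\delta$-corrections $\Theta_i$ of $M_{j+iT}$, define $F_i\colon M_{j+iT}\to M_j$ by
\begin{equation}\label{eq:F}
F_0=\id,\qquad F_{i+1}=F_i\circ\Theta_i\circ I_{j+iT,\,j+(i+1)T}.
\end{equation}
Conjugation by $I_{k,k+1}$ turns a $\delta$-correction into a $\mu\delta$-correction. Therefore, for $i\le k$,
\begin{equation}\label{eq:close}
F_i^{-1}\circ F_k=\Theta\circ I_{j+iT,\,j+kT}\qquad\text{for a $2\delta$-correction }\Theta .
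\end{equation}

\begin{definition}
Property $\mathrm P(\sigma,\gamma)$ means the following. For each $\delta>0$ there are $T$ and $C$, depending only on $\delta,\sigma,\gamma$ and the data, such that for every $j$ there are $C$-bi-Lipschitz $\delta$-corrections $\Theta_i$ for which the maps \eqref{eq:F} satisfy
\[|DF_i|,\,|D^2F_i|\le C\sigma^{iT}\ \text{ everywhere},\qquad J_{F_i}\ge C^{-1}(\sigma^me^{-\gamma})^{iT}\ \text{ on }W.\]
\end{definition}

Thus $\gamma$ is the rate at which the Jacobian falls behind the derivative. By (T2) and \eqref{eq:chain}, the choice $T=1$, $\Theta_i=\id$ shows that $\mathrm P(\mu,\gamma_0)$ holds with $\gamma_0=n\log(L\mu)\ge0$. Our goal is the following.

\begin{prop}\label{prop:tower}
Property $\mathrm P(\rho,0)$ holds.
\end{prop}

\subsection{One Scale}

We first transfer Proposition \ref{prop:jac} to $M_j$.

\begin{lemma}\label{lem:one}
For $0<\kappa\le1$ there are $A,C_0,\Lambda_0$, depending only on $m,L,\kappa$, such that the following holds for $\Lambda\ge\Lambda_0$. Let $F$ be a smooth map from $M_j$ to a Riemannian $m$-manifold, with $|DF|,|D^2F|\le R$ everywhere and $J_F\ge\theta R^m$ on $W$. Let $V\subset W(1/8)$ satisfy
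\[|U_t(V)\cap B(x,1)|\le\Lambda^{1/2}t^\kappa\qquad\text{for all }x\in M_j,\ t\ge\Lambda^{-A}.\]
Then there is a $\Lambda^A$-bi-Lipschitz $\Lambda^{-1/2}$-correction $\Phi$ with
\begin{gather*}
|D(F\circ\Phi)|\le C_0R,\qquad|D^2(F\circ\Phi)|\le\Lambda^AR\qquad\text{everywhere},\\
J_{F\circ\Phi}\ge C_0^{-1}\min\{\Lambda\theta,\Lambda^{-A}\}\,R^m\qquad\text{on }V.
\end{gather*}
\end{lemma}

\begin{proof}
Take the charts (T1) centered at a maximal $1/(2L)$-separated subset of $S_j$. Extend them to charts $2B\to W(1/2)$ by $(x,z)\mapsto(\zeta(x),z/4)$. The images of $B$ cover $W(1/8)$. Use $N'=N'(m,L)$ colors so that charts of equal color have disjoint images.

Let $a_1=1$, $A_c=A(m,\kappa,a_c)$, and $a_{c+1}=3A_c+1$. Put $F^0=F$ and $F^c=F^{c-1}\circ\Phi_c$. Here $\Phi_c$ is obtained by applying Proposition \ref{prop:jac}, with $a=a_c$, in every chart of color $c$. We apply it to $F^{c-1}$, with lengths in the target divided by a constant times $R$, and to the part of $V$ in the image of $B$. By induction and \eqref{eq:chain}, $|DF^c|\lesssim R$ and $|D^2F^c|\lesssim\Lambda^{3A_c}R$. So the hypotheses hold at the next step. Let $\Phi=\Phi_1\circ\dots\circ\Phi_{N'}$. For large $A$, only the bound on the Jacobian remains to be checked.

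Let $x\in V$ lie in the image of $B$ under a chart of color $c$. The point $y=\Phi_{c+1}\circ\dots\circ\Phi_{N'}(x)$ is within $C\Lambda^{-a_{c+1}}$ of $x$. By Proposition \ref{prop:jac} (3), either $J_{\Phi_c}(y)\gtrsim\Lambda$ or $J_{F^{c-1}}(\Phi_c(y))\gtrsim\Lambda^{-A_c}R^m$. All the maps $\Phi_1,\dots,\Phi_{N'}$ have Jacobian $\gtrsim1$, and $\Phi(x)\in W$. The bound follows in both cases.
\end{proof}

\subsection{All Scales}

Let $\nu=\mu e^{-\gamma_0}$, and fix $0<\kappa\le1$ with $\omega\rho^m\le\nu^\kappa$. With $A$ from Lemma \ref{lem:one} put
\[\epsilon=\frac{\log(1/\rho)}{2A}.\]
Note that $\epsilon$ depends only on the data.

\begin{lemma}\label{lem:improve}
Let $\mu\le\sigma<\sigma'\le\rho$ and $0\le\gamma\le\gamma_0$. Then $\mathrm P(\sigma,\gamma)$ implies $\mathrm P(\sigma',\gamma')$, where
\[\gamma'=\max\{0,\ \gamma+m\log(\sigma'/\sigma)-\epsilon\}.\]
\end{lemma}

\begin{proof}
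Let $0<\delta\le1/8$. Apply $\mathrm P(\sigma,\gamma)$ with $\delta/4$ to get $T$ and $C$. The new period is $T'=kT$, for a large $k$ to be fixed at the end. Put
\[\Lambda=\rho^{-T'/A}=e^{2\epsilon T'}.\]
Implicit constants may depend on $T$ and $C$, but not on $k$.

For any $j$, let $F_i$ be the maps given by $\mathrm P(\sigma,\gamma)$. Put $H_j=F_k\colon M_{j+T'}\to M_j$ and $V_j=H_j(W)$. By \eqref{eq:close}, $V_j\subset W(1/8)$ if $k\ge4$. We claim that
\begin{equation}\label{eq:Vthin}
|U_t(V_j)\cap B(x,1)|\lesssim t^\kappa\qquad\text{for }t\ge\nu^{T'} .
\end{equation}
Let $0\le i<k$. Then $V_j\subset F_i(W(1/2))$ by \eqref{eq:close}. On $W$ the least singular value of $DF_i$ is at least $J_{F_i}/|DF_i|^{m-1}\ge C^{-m}\nu^{iT}$. So $F_i(W)$ contains the $\frac12C^{-m}\nu^{iT}$-neighborhood of $V_j$. Next, $F_i$ is within distance $1$ of $I_{j,j+iT}$. By (T3) the set $W\cap F_i^{-1}(B(x,1))$ has volume $\lesssim\omega^{iT}$. Hence
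\[|F_i(W)\cap B(x,1)|\lesssim(\omega\sigma^m)^{iT}\le\nu^{\kappa iT}.\]
This proves \eqref{eq:Vthin}. Since $\Lambda^{-A}=\rho^{T'}\ge\nu^{T'}$, the sets $V_j$ satisfy the hypothesis of Lemma \ref{lem:one} when $k$ is large.

Now fix $j$. We construct maps $F_i'\colon M_{j+iT'}\to M_j$ with
\[|DF_i'|,\,|D^2F_i'|\le R_i:=(\sigma')^{iT'},\qquad J_{F_i'}\ge\theta_iR_i^m\ \text{ on }W,\]
starting from $F_0'=\id$ and $\theta_0=1$. Given $F_i'$, apply Lemma \ref{lem:one} to it and to $V_{j+iT'}$. With the resulting $\Phi$, put
\[F'_{i+1}=F'_i\circ\Phi\circ H_{j+iT'} .\]
By \eqref{eq:close} this has the form \eqref{eq:F}, with period $T'$. The correction moves points by at most $\delta/2+\Lambda^{-1/2}\le\delta$, and its bi-Lipschitz constant is independent of $i$ and $j$.

From \eqref{eq:chain} and $\Lambda^A\sigma^{T'}\le1$ we get
\[|DF'_{i+1}|+|D^2F'_{i+1}|\lesssim\bigl(\sigma^{T'}+\Lambda^A\sigma^{2T'}\bigr)R_i\lesssim\sigma^{T'}R_i .\]
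As $\sigma<\sigma'$, the left side is at most $R_{i+1}$ for large $k$. For the Jacobian we may take
\[\theta_{i+1}=q\min\{\Lambda\theta_i,\Lambda^{-A}\},\qquad q=(C_0C)^{-1}\exp\bigl(-(\gamma+m\log(\sigma'/\sigma))\,T'\bigr).\]
For large $k$ we have $q\Lambda\ge e^{-\gamma'T'}$. Fix $k$ so that all these requirements hold. By induction
\[\theta_i\ge\min\{1,q\Lambda^{-A}\}\,e^{-\gamma'iT'},\]
which is $\mathrm P(\sigma',\gamma')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Choose $N$ with $N\epsilon/2\ge\max\{\gamma_0,m\log(\rho/\mu)\}$. Start from $\mathrm P(\mu,\gamma_0)$ and apply Lemma \ref{lem:improve} $N$ times, with $\sigma'/\sigma=(\rho/\mu)^{1/N}$. Each time $\gamma$ drops by at least $\epsilon/2$, or becomes $0$.
\end{proof}

\subsection{Proof of Theorem 1B}\label{sec:pf1B}

Let $\rho=\tau^\alpha$. For each of the approximating towers take the maps $F_i$ given by $\mathrm P(\rho,0)$, with $j=0$ and $\delta=1/10$. Then
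\begin{equation}\label{eq:sing}
\text{all singular values of $DF_i$ on $W$ are $\asymp\rho^{iT}\asymp r_{iT}^\alpha$.}
\end{equation}
Since $S_0$ is a standard sphere and $m>n$, there is a bi-Lipschitz embedding $E$ of $W\subset M_0$ in $\R^m$. Define
\[f_k(p)=E\bigl(F_k(\phi_{kT}p,0)\bigr),\qquad p\in X.\]
Fix distinct $p,q\in X$ and $i\le k$. By \eqref{eq:close} and \eqref{eq:A3} we have $f_k(p)=E(F_i(p_i))$, where $p_i\in W(1/2)$ is within $2L+1$ of $(\phi_{iT}p,0)$. Define $q_i$ likewise.

Take the largest $i$ with $d(p,q)\le r_{iT}$, or $i=0$ if there is none. Then $\dist(p_i,q_i)\lesssim1$ by (A2), so $|f_k(p)-f_k(q)|\lesssim d(p,q)^\alpha$.

By (A1) there is a constant $C$ such that $d(p,q)\ge Cr_{iT}$ implies $\dist(p_i,q_i)\ge1$. Take the least $i$ with $d(p,q)\ge Cr_{iT}$. Every path from $p_i$ to $q_i$ then contains a part of length $1/2$ in $W$. Since $F_i$ is a diffeomorphism onto $M_0$, \eqref{eq:sing} gives $|f_k(p)-f_k(q)|\gtrsim d(p,q)^\alpha$.

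Both estimates hold once $k$ is large in terms of $d(p,q)$, with constants independent of $k$ and of the tower. The maps $f_k$ take values in the compact set $E(W)$. So as $k\to\infty$ they have a cluster point $f$ in the topology of pointwise convergence. It satisfies \eqref{eq:snow}. \qed

\section{Proof of the main Theorems}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:1} and Corollary \ref{cor:2}}

\begin{lemma}\label{lem:porous}
If $Y\subset\R^m$, $m\ge3$, is an LLC $2$-sphere, then $\dim_AY<m$.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.5]{BK} there is $C$ such that each ball in $Y$ of radius $t\le\diam Y/C$ is contractible in the concentric ball of radius $Ct$. Suppose that each point of a cube $Q$ of side $s$ is within $\epsilon s$ of $Y$, where $\epsilon$ is small. Triangulate $Q$ with mesh $\epsilon s$, send the vertices to nearest points of $Y$, and extend over the skeleta. We get a continuous map $Q\to Y$ moving points by $\lesssim\epsilon s$. By degree theory its image has interior points. This is impossible for a surface.

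So for some fixed $\epsilon>0$ there is no such cube, which means that $Y$ is porous. Porous subsets of $\R^m$ have Assouad dimension less than $m$ \cite[Theorem 5.2]{Lu}.
\end{proof}

If $f$ satisfies \eqref{eq:snow}, then $f(X)$ is LLC and has Assouad dimension $\dim_AX/\alpha$. So $\dim_AX<\alpha m$ by the lemma. Conversely, let $\dim_AX<s<\alpha m$. In Theorem 1A take $\tau$ so small that $C\tau<\tau^\alpha$. Then Theorem 1B applies. This proves Theorem \ref{thm:1}.

If $X$ embeds quasisymmetrically in $\R^m$, the lemma shows that its conformal Assouad dimension is less than $m$. Conversely, let $Y$ be a quasisymmetric image of $X$ with $\dim_AY<m$. Then $Y$ is LLC, and Theorem \ref{thm:1} applies to $Y$ for $\alpha$ close to $1$. Maps satisfying \eqref{eq:snow} are quasisymmetric. This proves Corollary \ref{cor:2}. \qed

\subsection{Proof of Theorem \ref{thm:3}}

The condition is necessary by Theorem \ref{thm:1}. For the converse let $\dim_A(\SB,d)<s<3\alpha$. We build a tower adapted to the Euclidean geometry, and then match two decompositions into shells, as is done for snowballs in \cite{Me}.

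By radial projection we may regard $d$ as a metric on the surface $X$ of the cube $[-\frac12,\frac12]^3$. We use freely that, for intersecting sets, the ratio of their $d$-diameters and the ratio of their Euclidean diameters control each other \cite[Chapter 10]{He}.

\smallskip
\emph{The tower.} Let $r_j=r_0\tau^j$, where $r_0$ is small and $1/\tau$ is a large integer. Let $\DC_j$ consist of the maximal dyadic squares in $X$ of $d$-diameter at most $r_j$. Each contains a $d$-ball of radius $\asymp r_j$, and intersecting squares of $\DC_j$ have comparable side length. The corners of these squares cut their boundaries into \emph{edges}, of $d$-diameter $\asymp r_j$. Coning off each square from its center gives an $(r_j,K)$-triangulation $\TC_j$, with $K$ independent of $\tau$. We identify $|\TC_j|$ with $X$, affinely on triangles.

Parametrize an edge $e=[v,v']$ of $\DC_j$ affinely by $[0,1]$. For $x\in e$ let
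\[t(x)=\diam_d[v,x]/\diam_de .\]
This function is nondecreasing, and $|t(x)-t(y)|\lesssim\diam_d[x,y]/r_j$. Send each vertex $x\in e$ of $\TC_{j+1}$ to the point
\[(1-\tau)\,\tau\lfloor t(x)/\tau\rfloor+\tau x\in e,\]
and extend affinely. We get a homeomorphism $h$ of each edge, fixing its ends.

Let $Q\in\DC_j$, and let $x,y\in\partial Q$ be vertices of $\TC_{j+1}$. The shorter arc of $\partial Q$ between them has $d$-diameter $\lesssim d(x,y)$ and meets boundedly many edges. So when $Q$ is scaled to unit size, $|h(x)-h(y)|\lesssim d(x,y)/r_j+\tau$. After one barycentric subdivision, Lemma \ref{lem:tutte} extends $h$ to a homeomorphism of $Q$. The resulting maps $|\TC_{j+1}|\to|\TC_j|$ have finite type and are $C\tau$-Lipschitz, with $C$ independent of $\tau$.

Smooth them by Lemma \ref{lem:smooth}. As in Subsection \ref{sec:pf1A} we obtain a tower approximating $X$, with contraction $C\tau<\tau^\alpha$ and growth $\tau^{-s}$. It is infinite. All $S_j$ have the underlying set $X$, and the identity $S_{j+1}\to S_j$ is uniformly bi-Lipschitz.

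Take $\rho$, $T$, $\Theta_i$, $F_i$ as in Subsection \ref{sec:pf1B}. Below $j=iT$ and $j'=j+T$.

\smallskip
\emph{Undoing the maps $h_j$.} There are uniformly bi-Lipschitz homeomorphisms $\Xi_j$ of $S_j\times[0,1]$ with
\[\Xi_j(x,1)=(x,1),\qquad\Xi_j(x,0)=(h_{j,j'}(x),0).\]
Indeed, $h_{j,j'}$ is a composition of $3T$ uniformly bi-Lipschitz maps, and it is enough to treat each factor. For the PL map $h$ above, interpolate linearly on each set $e\times[0,1]$, and extend radially over each box $Q\times[0,1]$. The other factors come from the two steps in the proof of Lemma \ref{lem:smooth}. They are supported in lenses or in round disks $D$, which have disjoint interiors and finitely many shapes. For these use the identity on $\partial D\times[0,1]$, and again extend radially.

\smallskip
\emph{The shells.} At a vertex of $\TC_j$, let $\sigma_j$ be the least side length of a square of $\DC_j$ containing it. Extend $\sigma_j$ affinely over the triangles. These functions are uniformly Lipschitz in the Euclidean metric, and the length element of $S_j$ is comparable to $|dx|/\sigma_j(x)$. For small $r_0$ and $\tau$ we have $\sigma_0\le1/2$ and $\sigma_{j'}\le\sigma_j/2$. In Subsection \ref{sec:pf1B} we choose
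\[E(x,z)=(1+z\sigma_0(x))\,x/|x| .\]
Since $h_{j,j'}$ moves points of $S_j$ by a bounded amount, $|f_{i+1}-f_i|\lesssim\rho^{iT}$. So the $f_i$ converge uniformly to a map $f_\infty$, which satisfies \eqref{eq:snow}.

On $S_j\times[0,1]$ define
\begin{align*}
Y_j^\pm(x,t)&=\bigl(1\pm(t\sigma_j(x)+(1-t)\sigma_{j'}(x))\bigr)\,x/|x|,\\
Z_j^\pm(x,t)&=E\circ F_i\circ\Theta_i\bigl(x,\pm(t+(1-t)\mu^T)\bigr).
\end{align*}
These are bi-Lipschitz embeddings. Almost everywhere the singular values of $DY_j^\pm$ are $\asymp\sigma_j(x)$. Those of $DZ_j^\pm$ are $\asymp\rho^j$, by \eqref{eq:sing}. The images of the maps $Y_j^\pm$ tile $E(W)\setminus\SB$. The images of $Z_j^+$ and $Z_j^-$ form the closure of $E(F_i(W))\setminus E(F_{i+1}(W))$. Put
\[f=Z_j^\pm\circ\Xi_j\circ(Y_j^\pm)^{-1}\]
on the image of $Y_j^\pm$. At the point $Y_j^\pm(x,0)=Y_{j'}^\pm(x,1)$ both definitions give $E(F_{i+1}(x,\pm1))$. On the boundary of $E(W)$ the map $f$ is the identity, and we extend it by the identity outside. Finally let $f(x/|x|)=f_\infty(x)$ on $\SB$.

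The point $f(Y_j^\pm(x,t))$ is within $C\rho^j$ of $f_\infty(x)$, so $f$ is continuous. The map $f_\infty$ is injective, and its values lie in the interior of every set $E(F_i(W))$. So $f$ is injective, hence a homeomorphism of $\R^3$. Off $\SB$ it is locally bi-Lipschitz with uniformly bounded dilatation. A closed set of finite area is removable for quasiconformal homeomorphisms of $\R^3$ \cite[Theorem 35.1]{Va}. Thus $f$ is quasiconformal. \qed

\section{Open Problems}

Theorem 1B holds in every dimension, while Theorem 1A depends on planar topology. Let $n\ge3$, and let $X$ be quasisymmetric to the round $n$-sphere, with $\dim_AX<\alpha(n+1)$. Does $X$ admit a map \eqref{eq:snow} to $\R^{n+1}$? It would be enough to approximate $X$ by towers with contraction $C\tau$. We know no substitute for Lemma \ref{lem:tutte} in these dimensions.

For $\alpha=1$ there are obstructions other than dimension, by \cite{La}. Suppose an LLC $2$-sphere of Assouad dimension less than $3$ has a bi-Lipschitz embedding in some Euclidean space. Does it have one in $\R^3$? Our method does not reach this case, because each application of Lemma \ref{lem:improve} uses up part of the gap between $\mu$ and $\rho$.

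\end{document}
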